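# The quenched invariance principle for random walks in random environment with small drift, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider nearest-neighbour random walks in i.i.d. uniformly elliptic environments on $\mathbb Z^d$, $d\ge3$. We prove that if the local drift is small in $L^1$, then the walk is transient and satisfies a law of large numbers and a quenched invariance principle. No symmetry, centering or ballisticity condition is assumed. In particular, the result covers every sufficiently small i.i.d. perturbation of simple random walk.

## 1. Introduction

Fix $d\ge3$ and $\kappa\in(0,1/(2d)]$. Under $\mathbb P$, let $\omega=(\omega_x)_{x\in\mathbb Z^d}$ be i.i.d. probability vectors on $\{\pm e_1,\dots,\pm e_d\}$ with $\omega_x(e)\ge\kappa$. Given $\omega$, let $P_x$ be the *quenched* law of the Markov chain $(X_n)$ that starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega_y(e)$. The local drift is $\mathbf d(x)=\sum_e e\,\omega_x(e)$.

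**Theorem 1.** There is $\varepsilon_0=\varepsilon_0(d,\kappa)>0$ with the following property. If $\mathbb E|\mathbf d(0)|\le\varepsilon_0$, then there are a deterministic $v\in\mathbb R^d$ and a deterministic positive definite matrix $\Sigma$ such that, for $\mathbb P$-almost every $\omega$:

1. $X_n/n\to v$, $P_0$-almost surely;
2. under $P_0$, the process $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)_{t\ge0}$ converges in law to Brownian motion with covariance $\Sigma$;
3. the walk is transient.

Moreover, $v\ne0$ if and only if Sznitman's ballisticity condition $(T')$ holds in some direction.

The zero-velocity case contains all the centrally symmetric laws, and it can also be reached from asymmetric disorder.

**Corollary 2.**

(a) If, in Theorem 1, $(\omega_0(e))_e$ and $(\omega_0(-e))_e$ have the same law, then $v=0$.

(b) Put $h_0=\min(\kappa,\varepsilon_0/2)$. Let $\omega$ be any i.i.d. environment with $\omega_x(e)\ge2\kappa$ and $|\mathbf d(x)|\le h_0/2$. Then for some $h\in\mathbb R^d$ with $|h|\le h_0$, the environment $\omega^h_x(e)=\omega_x(e)+h\cdot e/2$ satisfies the conclusions of Theorem 1 with $v=0$.

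### Previous results

For zero drift, the invariance principle is due to Lawler [L]. For small perturbations of simple random walk in $d\ge3$, the best results I know of are the following.

* Bricmont and Kupiainen [BK] proved the quenched invariance principle when the law of $\omega_0$ is invariant under all lattice isometries. Under this isotropy condition, Sznitman and Zeitouni [SZ] treated diffusions, and Bolthausen and Zeitouni [BZ] treated exit laws and transience.
* Baur and Bolthausen [BB] obtained exit laws and transience assuming only invariance under the $d$ coordinate reflections. They do not study exit times or the invariance principle.
* Baur [B] proved the invariance principle under reflection invariance when, in addition, one coordinate of the drift vanishes identically. He notes that removing this last assumption requires a control of large sojourn times, "which remains a major open problem".
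* Sznitman [S2], Ramírez and Saglietti [RS], and Fukushima and Ramírez [FR] proved ballisticity when the mean drift is large enough compared with the disorder.

Bolthausen, Sznitman and Zeitouni [BSZ] treated special high-dimensional models. Their examples show that the mean drift does not determine whether $v=0$. The recent preprints [O1, O2] prove the directional zero–one law and that directional transience implies ballisticity. These statements do not give transience or a scaling limit at zero velocity, and we do not use them.

Theorem 1 removes all the symmetry, balance and mean-drift hypotheses from the perturbative invariance principles above. Corollary 2(a) already removes the extra assumption in [B]. Furthermore, only the drift has to be small, and only in $L^1$, so the environment may be far from that of simple random walk. The theorem remains perturbative in the drift and does not address $d=2$.

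### Method

The starting point is the key idea of [BB]. One does not identify the limit in advance. Instead, at each scale one compares the walk with a homogeneous reference fitted to the *averaged exit moments at that scale*, and one crosses bad regions by enlarged steps. Here we fit a drift as well as a covariance, and alternate two estimates.

* Rough control with very high probability on all scales up to $\ell$ implies sharp concentration of the exit moments at scale $\ell$ (Section 3).
* Sharp concentration at scale $\ell$ implies rough control with very high probability at a larger scale (Section 4).

If the fitted drift ever clearly exceeds the fluctuations, the walk is ballistic. Otherwise the induction continues forever and the walk is diffusive.

Section 3 draws on three further ideas from the literature: many escape routes make traps unlikely [SZ]; homogenization yields large-scale regularity [AS]; and single-site influences can be estimated by Green functions [S2, GO]. The martingale identity (3.5) lets us manage with very weak regularity estimates.

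### Results used

Besides standard martingale theory, we use three published results.

**(E1) Balanced environments** ([GPT, Theorem 1.2]). Suppose $\mathbf d\equiv0$, and put $\mathbf a(x)=\operatorname{diag}(2\omega_x(e_i))_{i\le d}$. There is a deterministic diagonal matrix $\bar a\ge2\kappa I$ of trace one such that, for every stopping time $T$ and every $n\ge1$,
$$\mathbb P\Big(\Big|\tfrac1nE_0\sum_{i<T\wedge n}(\mathbf a(X_i)-\bar a)\Big|\ge Cn^{-\alpha}\Big)\le Ce^{-c\sqrt n}.$$
The constants $\alpha,c,C>0$ depend only on $d,\kappa$.

**(E2) Moment Efron–Stein inequality** ([BBLM, Theorem 2]). Let $F$ be a bounded function of finitely many independent variables. Let $V=\sum_z\sup|F-F'|^2$, where the $z$-th supremum is over all changes of the $z$-th variable. Then $\|F-\mathbb EF\|_q\le C\sqrt q\,\|V\|_{q/2}^{1/2}$ for $q\ge2$.

**(E3) Ballisticity criterion** ([BDR]). Let $l,l_2,\dots,l_d$ be an orthonormal basis, and let $N>\exp(100+4d\log^2\kappa)$ be an even integer. Set
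$$\mathcal B=\{x\in\mathbb Z^d:-N/2<x\cdot l<N,\ |x\cdot l_j|<25N^3\text{ for }j\ge2\}.$$
The *front* of $\mathcal B$ consists of the outer boundary sites with $x\cdot l\ge N$ and $|x\cdot l_j|<25N^3$ for $j\ge2$. Suppose that
$$\mathbb E\,P_x(\text{the walk does not leave }\mathcal B\text{ through its front})<N^{-15d-6}\tag{1.1}$$
for all $x\in\mathcal B$ with $x\cdot l\ge N/3$ and $|x\cdot l_j|<N^3$ for $j\ge2$. Then $(T')$ holds in direction $l$.

By [S1], $(T')$ in direction $l$ gives the law of large numbers with $v\cdot l>0$, all moments of the regeneration times, and a nondegenerate annealed invariance principle. By [RAS], the quenched invariance principle follows. Thus (1.1) implies conclusions 1–3 of Theorem 1, with $v\cdot l>0$.

## 2. Coarse steps

Constants $c,C$, the meaning of "large", and all $o(1)$ terms depend only on $d,\kappa$ unless stated otherwise. Matrices carry the operator norm. Let $\mathcal S$ be the set of symmetric matrices $A$ with $\kappa I\le A\le2I$. Put
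$$\delta=\frac1{40d},\qquad\theta=\frac\delta{30}.$$

Let $B(x,r)=\{y\in\mathbb Z^d:|y-x|<r\}$. We write $\tau_U$ for the exit time from $U$, and $\tau(x,r)=\tau_{B(x,r)}$. The hitting time of $y$ is $T_y$, and the first positive time at $y$ is $T_y^+$. The Green function $G_U(x,y)$ is the $P_x$-expected number of visits to $y$ before $\tau_U$. For finite $U$, the Markov property gives
$$E_x\tau_U^2\le2\big(\max_yE_y\tau_U\big)^2.\tag{2.1}$$

For real $r\ge1$, an *$r$-step* from $x$ is the walk run from $x$ until $\tau(x,r)$. Its normalized displacement $Z=(X_{\tau(x,r)}-x)/r$ satisfies $1\le|Z|\le1+1/r$. Define
$$b_r(x)=E_xZ,\qquad a_r(x)=E_xZZ^{\mathsf T},\qquad t_r(x)=r^{-2}E_x\tau(x,r).$$
These depend only on the environment in $B(x,r)$. The fitted parameters are
$$\beta_r=\mathbb Eb_r(0),\qquad A_r=\mathbb Ea_r(0),\qquad\bar t_r=\mathbb E\min(t_r(0),r).$$

Let $\bar a$ be the matrix given by (E1) for the balanced environment $\tilde\omega_x(e)=(\omega_x(e)+\omega_x(-e))/2$. With a constant $\eta>0$ to be fixed below, call a site $x$

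* **$r$-regular** if $|b_r(x)|\le\min(\eta,r^{-\theta})$ and $|a_r(x)-\bar a|\le\eta$;
* **$r$-typical** if $|b_r(x)-\beta_r|+|a_r(x)-A_r|+|t_r(x)/\bar t_r-1|\le r^{-\delta}$.

The lemmas in this section concern a fixed environment. For $A\in\mathcal S$, let $\varphi_A(x)=|A^{-1/2}x|^{-1/2}$, which is comparable to $|x|^{-1/2}$.

**Lemma 3 (barrier).** There is $\lambda\in(0,1/10)$ such that the following holds for $A\in\mathcal S$ and $z\in\mathbb R^d$. If $1\le r\le\lambda|x-z|$, $|a_r(x)-A|\le\lambda$ and $|b_r(x)|\le\lambda r/|x-z|$, then
$$E_x\varphi_A(X_{\tau(x,r)}-z)\le\varphi_A(x-z).$$

*Proof.* Since $d\ge3$,
$$\operatorname{tr}(AD^2\varphi_A)(y)=-\tfrac12(d-\tfrac52)|A^{-1/2}y|^{-5/2}\le-c|y|^{-5/2}.$$
With $s=|x-z|$, Taylor's formula bounds the expected increment by
$$r^2s^{-5/2}\big(-c+C|a_r(x)-A|+C|b_r(x)|s/r+Cr/s\big).$$
This is negative for small $\lambda$. ∎

**Lemma 4 (coupling).** There are constants $\Lambda\ge4$ and $J\ge1$ such that the following holds whenever $\eta\le J^{-2}$. Let $x,y$ be sites with $s=|x-y|\ge J$, and suppose all sites of $B(x,2\Lambda s)$ are $\lfloor s/J\rfloor$-regular. Then the exit points $X',Y'$ from $B(x,\Lambda s)$ of walks started at $x,y$ can be coupled so that
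$$E|X'-Y'|^{1/2}\le\tfrac12s^{1/2}.$$

*Proof.* Let $\mathcal W$ be the transport distance for the metric $|x-y|^{1/2}$. It metrizes weak convergence on compact sets.

For Brownian motion with covariance $A\in\mathcal S$, consider the exit laws from the unit ball started at $0$ and at a point $p$ with $|p|=1/\Lambda$. By the interior gradient estimate for solutions of $\operatorname{tr}(AD^2u)=0$, they differ by at most $C/\Lambda$ in total variation. Fix $\Lambda$ so large that their $\mathcal W$-distance is at most $\frac14\Lambda^{-1/2}$.

Suppose there were counterexamples with $J\to\infty$. Translate by $-x$ and divide by $\Lambda s$. Along a subsequence, $\bar a$ converges to some $A\in\mathcal S$, and the second starting point converges to some $p$ with $|p|=1/\Lambda$.

Put $r=\lfloor s/J\rfloor$ and $K=\Lambda s/r\in[\Lambda J,2\Lambda J]$. In the ball of radius 2, the rescaled $r$-steps have size at most $2/K$, conditional mean of norm at most $\eta/K=o(K^{-2})$, and conditional second moment $K^{-2}(A+o(1))$. By the martingale functional central limit theorem, each of the two chains of $r$-steps converges, up to its exit from this ball, to Brownian motion with covariance $A$.

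During a step, the rescaled walk stays within $2/K$ of the starting point of that step. Also, the exit point from the unit ball is an almost surely continuous functional of the Brownian path. Hence the two rescaled exit laws converge to the Brownian ones, and their distance is eventually less than $\frac12\Lambda^{-1/2}$. Undoing the scaling gives a contradiction. ∎

From now on,
$$\eta=\min(\kappa/4,\ \lambda^2/2,\ J^{-2}).$$

**Lemma 5 (hitting and aiming).**

(a) Let $U\subseteq\mathbb Z^d$, $z\in U$ and $s\ge1/\lambda$. Suppose every $y\in U$ with $|y-z|\ge s$ is $\lfloor\lambda|y-z|\rfloor$-regular. Then $P_x(T_z<\tau_U)\le C(s/|x-z|)^{1/2}$ for $x\ne z$.

(b) Put $c_1=\kappa/32$ and $C_1=4/c_1$. Let $y$ be $r$-regular, and let $q\in\mathbb R^d$ satisfy $|y-q|\ge C_1r$. Then with probability at least $c_1$, an $r$-step from $y$ decreases the distance to $q$ by at least $c_1r/2$.

*Proof.* (a) From the current position $y$, take a $\lfloor\lambda|y-z|\rfloor$-step. Repeat until the position lies outside $U$ or in $B(z,s)$. None of these steps visits $z$, so on $\{T_z<\tau_U\}$ the procedure stops in $B(z,s)$. By Lemma 3, $\varphi_{\bar a}(\cdot-z)$ is a nonnegative supermartingale along the stopped chain. Optional stopping gives the bound.

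(b) Let $Y=Z\cdot(q-y)/|q-y|$. Then $|Y|\le2$, $EY^2\ge\kappa$ and $|EY|\le\kappa/4$. Hence $EY_+\ge\kappa/8$, and so $P(Y\ge c_1)\ge c_1$. On this event the new squared distance is at most
$$|y-q|^2-2c_1r|y-q|+4r^2\le(|y-q|-c_1r/2)^2.\qquad∎$$

**Lemma 6 (clock).** Suppose $|b_r|\le\xi$ on $U=B(x,Kr)$, and $\varepsilon=K\xi+1/K+1/r$ is at most a small constant. Then
$$(1-C\varepsilon)\min_Ut_r\le t_{Kr}(x)\le(1+C\varepsilon)\max_Ut_r.$$

*Proof.* An $r$-step from a site of $U$ increases $|X-x|^2$ by $r^2(1+O(\varepsilon))$ in conditional mean. Starting from $x$, take $r$-steps until an endpoint lies outside $B(x,K'r)$, where $K'\in\{K-1,K\}$. By optional stopping, the expected number of steps is $K^2(1+O(\varepsilon))$. The total duration is at least $\tau_U$ if $K'=K$, and at most $\tau_U$ if $K'=K-1$. A step from $y$ has mean duration $r^2t_r(y)$, so the claim follows. ∎

We also use a **covering bound**. Suppose the event "$x$ is bad" depends only on the environment in $B(x,r)$ and has probability at most $p$. If $|U|p\le1$, then for real $m\ge1$,
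$$\mathbb P(\text{the bad sites of }U\text{ cannot be covered by at most }m\text{ balls of radius }2r)\le(|U|p)^m.\tag{2.2}$$
Indeed, on this event there are $\lfloor m\rfloor+1$ bad sites at mutual distances at least $2r$. For any given such sites, the badness events are independent.

## 3. Regularity implies concentration

**Proposition 7.** Let $L$ be a large real number. Suppose that
$$\mathbb P(0\text{ is not }r\text{-regular})\le\exp(-r^\theta)$$
for all integers $r\in[(\log L)^{0.11},L]$. Then $\mathbb P(0\text{ is not }L\text{-typical})\le L^{-3d}$.

The proof occupies this section. Set
$$m=(\log L)^{1.1},\qquad\rho=\lceil m^{2/\theta}\rceil,\qquad R=\rho^2,\qquad H=\exp(m^{0.8}).$$
All four quantities are $L^{o(1)}$. Let $\mathcal G$ be the event that both of the following hold.

* **(G1)** Every site of $B(0,5L)$ is $r$-regular for every integer $r\in[\rho,L]$.
* **(G2)** For every $x\in B(0,5L)$ and every integer $r\in[m^{0.1},R]$, the sites of $B(x,10R)$ that are not $r$-regular can be covered by at most $m$ balls of radius $2r$.

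For large $L$ we have $CR^d\exp(-m^{0.1\theta})\le e^{-2}$. So (2.2) and a union bound give
$$\mathbb P(\mathcal G^c)\le CL^{d+1}(e^{-m^2}+e^{-2m})\le e^{-m}.\tag{3.1}$$
This is smaller than any negative power of $L$. In Lemmas 8–10 we fix $\omega\in\mathcal G$.

### 3.1. Control of traps

**Lemma 8.** If $x\in B(0,5L)$ and $y$ is a site with $0<|x-y|\le R$, then
$$P_x\big(T_y<T_x^+\wedge\tau(x,10R)\big)\ge1/H.$$

*Proof.* Put $D=m^{2/3}$, $s_0=Dm^{0.1}=m^{23/30}$ and $C_2=4C_1+4$. We steer the walk along a broken line from $x$ to $y$, using steps that grow with the distance from its ends.

*Choice of the line.* Choose $w$ uniformly in the Euclidean ball of radius $R$ about $x+4Re_1$. For $p\in\{x,y\}$ we have $2R\le|w-p|\le6R$, and the direction of $w-p$ has density at most $C$ on the sphere.

On the segment $[p,w]$, place waypoints at the distances $s_0(1+1/D)^i$, $i\ge0$, from $p$, and one at $w$. To each such waypoint $q$ assign the power of two
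$$r_q\in\big[\,|q-p|/D,\ 2|q-p|/D\,\big).$$
Thus $m^{0.1}\le r_q\le12R/D$.

List the waypoints in order from $x$ to $w$ and then from $w$ to $y$, so that $w$ appears twice. There are at most $CD\log R$ of them. If $q'$ follows $q$ in the list, then
$$|q-q'|\le r_{q'},\qquad r_q\le4r_{q'}.\tag{3.2}$$
All the balls $B(q,C_2r_q)$ lie in $B(x,10R)$.

Call $w$ *admissible* if each ball $B(q,C_2r_q)$ avoids $x$ and contains only $r_q$-regular sites. Fix $p$, a power of two $r$, and a point $z$ that is either $x$ or one of the centres given by (G2) for this $r$. Suppose a waypoint $q$ on $[p,w]$ with $r_q=r$ is within $(C_2+2)r$ of $z$. Since $|q-p|>Dr/2$, the direction of $w-p$ is then within angle $C/D$ of that of $z-p$. This has probability at most $CD^{1-d}\le Cm^{-4/3}$.

Summing over $p,r,z$, the probability that $w$ is not admissible is at most $Cm^{-1/3}\log R<1$. Fix an admissible $w$.

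*Steering.* First force the walk along a shortest lattice path from $x$ to a site nearest to the first waypoint. This takes at most $Cs_0$ jumps.

Suppose the walk is within $C_1r_q$ of a waypoint $q$. By (3.2), it is within $(4C_1+1)r_{q'}$ of the next waypoint $q'$. Apply Lemma 5(b) a bounded number of times. With probability at least $c$, the walk comes within $C_1r_{q'}$ of $q'$ without leaving $B(q',C_2r_{q'})$, and hence without visiting $x$.

After the last waypoint the walk is within $2s_0$ of $y$. Force it to $y$ along a lattice path of length at most $Cs_0$ that avoids $x$. The whole procedure succeeds with probability at least
$$\exp(-Cs_0-CD\log R)\ge\exp(-m^{0.8}).\qquad∎$$

**Lemma 9.** For $U\subseteq B(0,5L)$ and $x,z\in U$,
$$G_U(x,z)\le CH\min\{1,(\rho/|x-z|)^{1/2}\}.\tag{3.3}$$
Uniformly in $x\in B(0,L)$ and $r\in[\sqrt L,2L]$,
$$L^{-o(1)}\le t_r(x)\le L^{o(1)}.\tag{3.4}$$

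*Proof.* By (G1) and Lemma 5(a) with $s=\rho/\lambda$, we have $P_x(T_z<\tau_U)\le C(\rho/|x-z|)^{1/2}$. At $x=z+Re_1$ this is at most $1/2$. Lemma 8 therefore gives $P_z(\tau_U<T_z^+)\ge1/(2H)$, that is, $G_U(z,z)\le2H$. This proves (3.3).

For (3.4), put $K_0=\rho^{\theta/2}$. As long as the current radius $r$ is at least $K_0\rho$, replace it by $\lfloor r/K_0\rfloor$ and apply Lemma 6 with $\xi=\rho^{-\theta}$. All balls involved stay in $B(0,5L)$, so (G1) applies, and $\varepsilon=o(1)$.

Each application loses a factor at most 2 in either direction. There are $o(\log L)$ applications because $K_0\to\infty$. The final radius $r_*$ lies in $[\rho,K_0\rho)$, and at that radius (3.3) gives $1\le E_y\tau(y,r_*)\le Cr_*^dH$. Since $r_*$ and $H$ are $L^{o(1)}$, (3.4) follows. ∎

### 3.2. A gradient bound

Write $Qu(x)=\sum_e\omega_x(e)u(x+e)$.

**Lemma 10.** Suppose $Qu=u$ in $B(0,\sqrt L)$ and $|u|\le1$. Then $|u(x)-u(y)|\le L^{-1/7}$ for neighbouring sites $x,y$ with $|x|\le L^{1/3}$.

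*Proof.* Put $S=L^{1/3}$, $k=\lceil m\rceil$, $S'=4k\Lambda S$ and $j_*=\lceil H\log L\rceil$. For $1\le j\le j_*+1$, define
$$\mu_j=\max\{|u(x)-u(y)|:\ |x|\le jS',\ |x-y|\le R\}.$$
Since $(j_*+2)S'<\sqrt L$, all the walks below stay in the region where $Qu=u$.

Let $j\le j_*$, and take distinct $x,y$ as in the definition of $\mu_j$. By Lemma 8, the exit law from $B(x,10R)$ started at $x$ dominates $1/H$ times the exit law started at $y$. So the two exit points can be coupled to coincide with probability at least $1/H$. In any case they are at distance at most $22R$.

If they differ, apply the coupling of Lemma 4 repeatedly, as long as the distance lies in $(R,S]$, but at most $k$ times. This is allowed by (G1), because $R/J\ge\rho$. The square root of the distance is a supermartingale, and each application at least halves it in conditional mean. Hence, given the two exit points, the probability of finishing at distance greater than $R$ is at most
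$$\zeta=(22R/S)^{1/2}+\sqrt{22}\,2^{-k}=L^{-1/6+o(1)}.$$

The first walk moves by at most $S'$ in total, and $u$ is a martingale along each walk. Therefore
$$\mu_j\le(1-1/H)\mu_{j+1}+2\zeta.$$
Iteration gives $\mu_1\le2/L+2H\zeta\le L^{-1/7}$. ∎

### 3.3. Proof of Proposition 7

Let $U=B(0,L)$, $\tau=\tau_U$ and $G=G_U$. Consider $\Xi=f(X_\tau)+\gamma\tau$ in the following cases:

* $\gamma=0$, and $f(x)=x_i/L$ or $f(x)=x_ix_j/L^2$;
* $\gamma=L^{-2}$ and $f=0$.

Let $u(x)=E_x\Xi$ on $U$ and its outer boundary. Then $u=Qu+\gamma$ in $U$. The possible values of $u(0)$ are the entries of $b_L(0)$ and $a_L(0)$, and $t_L(0)$. Put
$$\Gamma(z)=\sum_e\omega_z(e)\big(u(z+e)-Qu(z)\big)^2.$$
The martingale $u(X_{n\wedge\tau})+\gamma(n\wedge\tau)$ has terminal value $\Xi$. Summing its conditional variances gives
$$\sum_{z\in U}G(0,z)\Gamma(z)=\operatorname{Var}_{P_0}(\Xi).\tag{3.5}$$

*Influence of one site.* Change $\omega_z$ to another $\kappa$-elliptic vector, and mark the new objects by primes. In $U$ we have $(I-Q')(u'-u)=(Q'-Q)u$, and the right side is supported at $z$. Therefore
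$$u'(0)-u(0)=G'(0,z)\sum_e\omega'_z(e)\big(u(z+e)-Qu(z)\big).$$
The sum is at most $(\Gamma(z)/\kappa)^{1/2}$ in absolute value. Moreover,
$$G(0,z)=\frac{P_0(T_z<\tau)}{\sum_e\omega_z(e)P_{z+e}(\tau<T_z)},$$
and the hitting probabilities in this formula do not depend on $\omega_z$. Hence $G'(0,z)\le G(0,z)/\kappa$.

Apply (E2) to $F=\min(u(0),L)$. Truncation is 1-Lipschitz, so
$$V\le\kappa^{-3}\sum_{z\in U}G(0,z)^2\,\Gamma(z).\tag{3.6}$$

*The bound on $\mathcal G$.* For $y\in U$ we have $E_y\tau\le4L^2t_{2L}(y)$. By (3.4) and (2.1), both $\max|u|$ and $\operatorname{Var}_{P_0}(\Xi)$ are at most $L^{o(1)}$.

In $U'=B(0,\sqrt L)$, write
$$u(y)=E_yu(X_{\tau_{U'}})+\gamma E_y\tau_{U'}.$$
The second term is at most $L^{-1+o(1)}$ by (3.4). Lemma 10 applies to the first term after normalization. Since $\Gamma(z)\le\max_e|u(z+e)-u(z)|^2$, we obtain
$$\Gamma(z)\le L^{-2/7+o(1)}\qquad\text{for }|z|\le L^{1/3}.$$

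Split the sum in (3.6) at $|z|=L^{1/(7d)}$. There are at most $CL^{1/7}$ inner sites, so by (3.3) they contribute at most $L^{-1/7+o(1)}$. At the outer sites, (3.3) gives $G(0,z)\le L^{-1/(14d)+o(1)}$. Use this for one factor of $G$ and (3.5) for the remaining sum. Altogether,
$$V\le L^{-1/(15d)}\qquad\text{on }\mathcal G.$$

*Conclusion.* In every environment, $V\le CL^{d+2}$. Take $q=1000d^2$. By (3.1) and (E2), $\|F-\mathbb EF\|_q\le CL^{-1/(30d)}$. Markov's inequality gives
$$\mathbb P\big(|F-\mathbb EF|>L^{-1/(35d)}\big)\le CL^{-4d}.$$
The truncation has no effect when $\gamma=0$. When $\gamma=L^{-2}$, it has no effect on $\mathcal G$, and $\mathbb EF=\bar t_L\ge L^{-o(1)}$ by (3.4). Since $\delta<1/(35d)$, the proposition follows. ∎

## 4. Concentration implies control at a larger scale

The next lemma concerns a fixed environment. It assumes nothing about the bad sites except that they are covered by few balls.

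**Lemma 11.** Let $\ell,K,N\ge1$, $L=K\ell$, $\beta\in\mathbb R^d$, $A\in\mathcal S$ and $\xi\ge0$. Suppose that, outside a union of at most $N$ balls of radius $2\ell$, every $y\in B(0,L)$ satisfies
$$|b_\ell(y)-\beta|\le\xi,\qquad|a_\ell(y)-A|\le\xi.$$
If $\varepsilon=K(|\beta|+\xi)+N^3/K+|\operatorname{tr}A-1|$ is at most a small constant, then
$$|a_L(0)-A|\le C\varepsilon,\qquad|b_L(0)-K\beta|\le C\big(K\xi+N^3/K+\varepsilon K|\beta|\big).$$

*Proof.* Discard the balls that miss $B(0,L)$. The remaining centres $z_i$ satisfy $|z_i|\le2L$. Put
$$W=\bigcup_iB(z_i,\ell/\lambda),\qquad W^+=\bigcup_iB(z_i,C_3N^2\ell),\qquad\Phi(y)=\sum_i\varphi_A(y-z_i).$$
On $W$ we have $\Phi\ge c_3\ell^{-1/2}$ for a constant $c_3>0$. Choose the constant $C_3>1/\lambda$ so that $\Phi\le\frac12c_3\ell^{-1/2}$ outside $W^+$.

Decompose the walk from 0 into steps. From a site outside $W$, take an $\ell$-step, called *ordinary*. From a site in $W$, run until the exit from $W^+$; call this step *exceptional*. Stop at the end of the step during which $\tau(0,L)$ occurs, and let $\sigma$ be this time. All steps start in $B(0,L)$. Their number is at most $\tau(0,L)$ and so has finite mean.

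A connected lattice set covered by at most $N$ balls of radius $C_3N^2\ell$ has diameter at most $CN^3\ell$. So the path of every step has diameter at most $CN^3\ell$. With $Y=X_\sigma/L$, this gives
$$|Y-X_{\tau(0,L)}/L|\le CN^3/K.\tag{4.1}$$

At $y\in B(0,L)\setminus W$ we have $\ell/\lambda\le|y-z_i|\le3K\ell$, $|b_\ell(y)|\le\varepsilon/K$ and $|a_\ell(y)-A|\le\varepsilon$. By Lemma 3, $\Phi$ is a supermartingale along ordinary steps. An exceptional step ends outside $W^+$, so the conditional probability that another one ever follows is at most $1/2$. The expected number of exceptional steps is therefore at most 2.

Let $\nu K^2$ be the expected number of ordinary steps. Sum the conditional increments of $X/L$ and of $XX^{\mathsf T}/L^2$ over all steps. This gives
$$E_0Y=\nu K\beta+O(\nu K\xi+N^3/K),$$
$$E_0YY^{\mathsf T}=\nu A+O\big(\nu K(|\beta|+\xi)+N^3/K\big).$$
By (4.1), $|Y|^2=1+O(\varepsilon)$. Taking the trace in the second identity shows that $\nu=1+O(\varepsilon)$. Substituting this into both identities and using (4.1) completes the proof. ∎

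**Proposition 12.** Let $\ell$ be large, and suppose that $A_\ell\in\mathcal S$ and $\mathbb P(0\text{ is not }\ell\text{-typical})\le\ell^{-3d}$. Let $1\le K\le\ell$ and $L=K\ell$. Suppose that
$$\varepsilon=K(|\beta_\ell|+\ell^{-\delta})+K^{-1/2}$$
is at most a small constant. Then, with probability at least $1-\exp(-K^{1/6})$,
$$|a_L(0)-A_\ell|\le C\varepsilon,\qquad|b_L(0)-K\beta_\ell|\le C\big(K\ell^{-\delta}+K^{-1/2}+\varepsilon K|\beta_\ell|\big).$$

*Proof.* We have $|B(0,L)|\ell^{-3d}\le e^{-1}$. By (2.2), with the stated probability, the sites of $B(0,L)$ that are not $\ell$-typical are covered by at most $N=K^{1/6}$ balls of radius $2\ell$. Apply Lemma 11 with $\xi=\ell^{-\delta}$, noting that $|\operatorname{tr}A_\ell-1|\le3/\ell$. ∎

## 5. The induction

For real $r$, let $\mathbf I(r)$ be the statement
$$\mathbb P\Big(|b_r(0)|\le r^{-\theta}\ \text{ and }\ |a_r(0)-\bar a|\le\eta-r^{-\theta}\Big)\ge1-\exp(-r^\theta).$$
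It implies $\mathbb P(0\text{ is not }r\text{-regular})\le\exp(-r^\theta)$. The next lemma is the only place where the smallness of the drift is used.

**Lemma 13.** There is $r_0=r_0(d,\kappa)$ with the following property. For every $L_0\ge r_0$ there is $\varepsilon_0=\varepsilon_0(d,\kappa,L_0)>0$ such that $\mathbb E|\mathbf d(0)|\le\varepsilon_0$ implies $\mathbf I(r)$ for all $r\in[r_0,L_0]$.

*Proof.* First consider the balanced environment $\tilde\omega$, and mark its quantities by tildes. Its walk is a martingale, so $\tilde b_r=0$. With $\tau=\tau(0,r)$, optional stopping gives
$$r^2\tilde a_r(0)=\tilde E_0\sum_{i<\tau}\tilde{\mathbf a}(X_i),\qquad r^2\le\tilde E_0\tau\le\max_y\tilde E_y\tau\le(r+1)^2.$$
Take $n=\lceil Mr^2\rceil$ with $M\ge1$. By (2.1), $\tilde E_0(\tau-n)_+\le Cr^2/M$. So by (E1), with probability at least $1-Ce^{-cr}$,
$$|\tilde a_r(0)-\bar a|\le C\big(Mn^{-\alpha}+1/M+1/r\big).$$
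Choose $M$ large, and then $r_0$ large. For $r\ge r_0$, the right side is then at most $\eta/4$, the exceptional probability is at most $\frac12\exp(-r^\theta)$, and $r^{-\theta}\le\eta/2$.

There are only finitely many sets $B(0,r)$ with $r\le L_0$. Their exit laws are uniformly continuous functions of the $\kappa$-elliptic environment in $B(0,L_0)$. Also, $|\omega_x(e)-\tilde\omega_x(e)|\le|\mathbf d(x)|/2$. Hence there is $\zeta=\zeta(d,\kappa,L_0)>0$ such that $\max_{B(0,L_0)}|\mathbf d|\le\zeta$ implies
$$|b_r(0)|+|a_r(0)-\tilde a_r(0)|\le\min(\eta/4,L_0^{-\theta})\qquad\text{for all }r\in[r_0,L_0].$$
This condition on $\mathbf d$ fails with probability at most $CL_0^d\varepsilon_0/\zeta$. Choose $\varepsilon_0$ so that this is at most $\frac12\exp(-L_0^\theta)$. ∎

Fix $L_0=L_0(d,\kappa)$ so large that the following argument is valid for every $\ell\ge\sqrt{L_0}$. Take $\varepsilon_0$ from Lemma 13.

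Suppose $\ell\ge\sqrt{L_0}$ and $\mathbf I(r)$ holds on $[r_0,\ell]$. Then Proposition 7 applies at scale $\ell$. Moreover, $\mathbf I(\ell)$ gives
$$|\beta_\ell|\le2\ell^{-\theta},\qquad|A_\ell-\bar a|\le\eta-\ell^{-\theta}+Ce^{-\ell^\theta}\le\eta.\tag{5.1}$$
In particular $A_\ell\in\mathcal S$, so Proposition 12 is available. There are two cases.

### Case 1: $|\beta_\ell|\le\ell^{-\delta/2}$

Take $K=\ell^{\delta/4}$ and $L=K\ell$. By Proposition 12, with probability at least $1-\exp(-\ell^{\delta/24})$,
$$|b_L(0)|+|a_L(0)-A_\ell|\le C\ell^{-\delta/8}.$$
Since $\theta(1+\delta/4)<\delta/24$, we have $L^\theta\le\ell^{\delta/24}$. For large $\ell$ we also have
$$C\ell^{-\delta/8}+Ce^{-\ell^\theta}\le\min\big(L^{-\theta},\ \ell^{-\theta}-L^{-\theta}\big).$$
Together with (5.1), this proves $\mathbf I(\ell^{1+\delta/4})$.

### Case 2: $|\beta_\ell|>\ell^{-\delta/2}$

We verify (1.1). Put
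$$l=\beta_\ell/|\beta_\ell|,\qquad K=|\beta_\ell|^{-3/4},\qquad L=K\ell,\qquad g=K|\beta_\ell|=|\beta_\ell|^{1/4}.$$
By (5.1), $c\ell^{3\theta/4}\le K\le\ell$ and $\ell^{-1}\le g=o(1)$. Also $K\ell^{-\delta}\le g\ell^{-\delta/2}$ and $K^{-1/2}=g^{3/2}$. Thus Proposition 12 applies with $\varepsilon\le3g$. It shows that each site $y$ satisfies
$$|b_L(y)-gl|\le g/2\tag{5.2}$$
with probability at least $1-\exp(-c\ell^{\theta/8})$.

Let $N$ be an even integer in $[\ell^{10},\ell^{10}+2]$, and let $\mathcal B$ be the box of (E3). Outside an event of probability at most $CN^{3d}\exp(-c\ell^{\theta/8})$, (5.2) holds throughout $\mathcal B$. Fix such an environment, and a starting point $x$ as in (E3).

Take $L$-steps from $x$ until the end of the step during which the walk leaves $\mathcal B$, but at most $k=\lceil4N/(gL)\rceil$ of them. Write the displacement as the sum of the conditional means plus a martingale $M_j$. Each conditional mean has $l$-component at least $gL/2$ and norm at most $2gL$. By the maximal Azuma inequality,
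$$P_x\Big(\max_{j\le k}|M_j|>N/10\Big)\le2d\exp(-cNg/L)\le e^{-\ell}.$$

On the complementary event, the walk leaves $\mathcal B$ within $k$ steps, since otherwise its $l$-coordinate would increase by at least $2N-N/10$. Up to the exit, its $l$-coordinate is at least $N/3-N/10-2L>0$, and its distance from $x$ is at most $10N$. So it leaves through the front.

The left side of (1.1) is therefore at most $CN^{3d}\exp(-c\ell^{\theta/8})+e^{-\ell}$. For large $\ell$ this is less than $N^{-15d-6}$.

### The dichotomy

If Case 2 never occurs, then Case 1 extends $\mathbf I$ from any interval $[r_0,L']$ with $L'\ge L_0$ to $[r_0,(L')^{1+\delta/4}]$. Starting from Lemma 13, we conclude that one of the following holds.

* **(Ballistic)** Condition (1.1) holds for some $l$ and $N$.
* **(Diffusive)** $\mathbf I(r)$ holds for all $r\ge r_0$, and for all large $\ell$,
$$|\beta_\ell|\le\ell^{-\delta/2},\qquad A_\ell\in\mathcal S,\qquad\mathbb P(0\text{ is not }\ell\text{-typical})\le\ell^{-3d}.\tag{5.3}$$

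In the ballistic alternative, Theorem 1 follows from (E3).

## 6. The diffusive alternative

We now prove conclusions 1–3 of Theorem 1, with $v=0$, in the diffusive alternative. Note that an $\ell$-typical site satisfies $|b_\ell|\le2\ell^{-\delta/2}$.

**Convergence of the fitted parameters.** Let $\ell$ be large, $K\in[\ell^{\delta/16},\ell^{\delta/4}]$ and $L=K\ell$. Since $a_L(0)$ is bounded, Proposition 12 gives
$$|A_L-A_\ell|\le C\ell^{-\delta/32}.$$
By (5.3), with positive probability the origin is $L$-typical and all sites of $B(0,L)$ are $\ell$-typical. Lemma 6, applied in such an environment, gives the deterministic bound
$$|\log\bar t_L-\log\bar t_\ell|\le C\ell^{-\delta/16}.$$
These errors are summable along a sequence $\ell_{j+1}=\ell_j^{1+\delta/16}$. Every $L\in[\ell_{j+1},\ell_{j+2}]$ can be compared with $\ell_j$, because $(1+\delta/16)^2\le1+\delta/4$. Hence, as $L\to\infty$,
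$$A_L\to A_\infty\in\mathcal S,\qquad\bar t_L\to t_\infty\in(0,\infty).$$

By (5.3) and Borel–Cantelli, almost surely every site of $B(0,\ell^2)$ is $\ell$-typical for all sufficiently large integers $\ell$. By $\mathbf I$ and Borel–Cantelli, almost surely every site $y$ with $|y|$ sufficiently large is $\lfloor\lambda|y|\rfloor$-regular. Fix an environment with both properties. Thresholds and constants may now depend on it.

**Invariance principle.** Let $\ell=\lfloor n^{1/(2+\delta/2)}\rfloor$ and $K=\sqrt n/\ell$, so that $K\sim\ell^{\delta/4}$. Let $0=\sigma_0<\sigma_1<\cdots$ be the times at which successive $\ell$-steps end. Fix $T>0$. For large $n$, the first $\lceil TK^2\rceil$ steps stay in $B(0,\ell^2/2)$.

The increments of $X_{\sigma_j}/\sqrt n$ are bounded by $2/K$. Their conditional second moments are $K^{-2}(A_\infty+o(1))$, uniformly. The norms of their conditional means sum to $O(TK\ell^{-\delta/2})=o(1)$. By the martingale functional central limit theorem,
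$$n^{-1/2}X_{\sigma_{\lfloor tK^2\rfloor}},\qquad0\le t\le T,$$
converges in law to Brownian motion with covariance $A_\infty$.

The durations of these steps have conditional means $\ell^2(t_\infty+o(1))$, uniformly. For $y\in B(x,\ell)$ we have $E_y\tau(x,\ell)\le4\ell^2t_{2\ell}(y)$, and the relevant sites $y$ are $2\ell$-typical. So by (2.1) the durations have conditional second moments $O(\ell^4)$. Doob's inequality gives
$$\sup_{t\le T}\big|n^{-1}\sigma_{\lfloor tK^2\rfloor}-t_\infty t\big|\to0\qquad\text{in }P_0\text{-probability}.$$
Within a step the walk moves by at most $2\ell=o(\sqrt n)$. Since $T$ is arbitrary, inverting the time change proves conclusion 2, with $v=0$ and $\Sigma=A_\infty/t_\infty$.

**Law of large numbers.** Now take $\ell=\lceil2\sqrt n\,\rceil$ and $k=\lceil n/\ell\rceil$. Each $\ell$-step lasts at least $\ell$ units of time, so the first $k$ steps cover the time interval $[0,n]$. For large $n$ they stay in $B(0,\ell^2)$. If $M_j$ is their martingale part, then
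$$|X_n|\le2\ell+2k\ell^{1-\delta/2}+\max_{j\le k}|M_j|.$$
The first two terms are $o(n)$. For each $\varepsilon>0$, Azuma's inequality gives
$$P_0\Big(\max_{j\le k}|M_j|>\varepsilon n\Big)\le2d\exp(-c\varepsilon^2\sqrt n).$$
Borel–Cantelli shows that $X_n/n\to0$ almost surely.

**Transience.** Lemma 5(a) applies with $U=\mathbb Z^d$, $z=0$ and some finite $s=s(\omega)$. Hence $P_x(T_0<\infty)<1$ for large $|x|$. The chain is irreducible, so it is transient.

Finally, $(T')$ implies $v\ne0$. Conversely, $v\ne0$ forces the ballistic alternative, and hence $(T')$. This completes the proof of Theorem 1. ∎

## 7. Proof of Corollary 2

(a) Under the annealed law $\mathbb EP_0$, the processes $(X_n)$ and $(-X_n)$ have the same distribution. Since $v$ is deterministic, $v=-v$.

(b) Theorem 1 applies to $\omega^h$ for every $h$ in the closed ball $\mathbb B=\{|h|\le h_0\}$. Let $v(h)$ be its velocity. The local drift of $\omega^h$ is $\mathbf d(x)+h$. By the martingale law of large numbers,
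$$v(h)\cdot h\ge h_0^2/2\qquad\text{when }|h|=h_0.\tag{7.1}$$

Suppose $v(h)\ne0$ for all $h\in\mathbb B$. By the dichotomy, each $\omega^h$ satisfies (1.1) for some direction $l(h)$ and some $N$. These are finitely many strict inequalities on a finite box, so they persist for $h'$ near $h$. Thus $v(h')\cdot l(h)>0$ for all $h'$ in a neighbourhood of $h$.

A partition of unity now gives a continuous map $\Psi:\mathbb B\to\mathbb R^d$ with $\Psi(h)\cdot v(h)>0$ everywhere. By Brouwer's theorem, the map $h\mapsto-h_0\Psi(h)/|\Psi(h)|$ has a fixed point. At this point $|h|=h_0$ and $v(h)\cdot h<0$, which contradicts (7.1). ∎
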